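# One Sample Gives the Optimal XOS Prophet Inequality: A Short Proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chawla and Dang proved a $1/(6\sqrt3)$-competitive single-sample prophet inequality for XOS and capped-XOS valuations in the Game of Googol model. We give a one-page proof that achieves the optimal ratio $1/2$. The algorithm makes $n+1$ calls to an arbitrary offline allocation rule. Its analysis is one induction and uses no earlier result.

## 1. Model and results

There are $n$ buyers and $m$ items. A bundle is a vector in $\{0,1\}^m$ (indivisible items) or in $[0,1]^m$ (divisible items). An allocation is feasible if its bundles sum to at most $\mathbf 1$. As in [CD1], $\mathrm{Opt}(w)$ is the maximum welfare of a feasible allocation for the valuation profile $w$, and this maximum is assumed to be attained.

Valuations are normalized and monotone, and have *supporting prices*: for every bundle $x$ there is a vector $q\ge0$ such that

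$$q\cdot x=v(x),\qquad q\cdot y\le v(y)\quad\text{for all bundles }y\le x. \tag{1}$$

This is the assumption of [CD1]. It holds for the following classes (put $q_j=0$ when $x_j=0$).

- **XOS**, the maxima of nonnegative additive functions. Take the function attaining the maximum at $x$.
- **Capped-XOS**, the maxima of functions $\sum_j a_j\min\{x_j,c_j\}$ with $a,c\ge0$. Take the function attaining the maximum at $x$ and set $q_j=a_j\min\{x_j,c_j\}/x_j$.
- **Concave valuations of one divisible item.** Take $q=v(x)/x$.

**The Game of Googol** [CCES, DKLRS]. An adversary fixes two valuations $v_i^0,v_i^1$ for each buyer, and an arrival order. Independent fair bits $\sigma_i$ then determine the *sample* $s_i=v_i^{\sigma_i}$ and the *real valuation* $r_i=v_i^{1-\sigma_i}$. The algorithm sees all samples in advance, but is not told the order. When buyer $i$ arrives, it sees $r_i$ and irrevocably gives her a bundle. It is *$c$-competitive* if its allocation is feasible and its expected welfare is at least $c\,\mathbb E\,\mathrm{Opt}(r)$.

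Such a guarantee also holds when $s_i$ and $r_i$ are independent draws from an unknown distribution $\mathcal D_i$: draw $v_i^0$ and $v_i^1$ from $\mathcal D_i$.

### Previous results

With known distributions, the optimal ratio for XOS is $1/2$ [FGL]. With one sample, Rubinstein, Wang and Weinberg obtained $1/2$ for a single item [RWW], and Dütting et al. obtained $1/576$ for XOS [DKLRS].

To our knowledge, the best single-sample bound for XOS is the main theorem of Chawla and Dang [CD1, Theorems 6.1 and 6.2]. It gives the ratio $1/(6\sqrt3)\approx0.096$ for both XOS and capped-XOS. Their algorithm runs in polynomial time for XOS, given demand and supporting-price queries, and for concave capped-XOS, given oracles for concave maximization. They also obtain $(1-1/e)/2-\varepsilon$ for concave valuations of one divisible item. Their later paper [CD2] obtains $1/120$ for subadditive valuations.

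The proof in [CD1] combines:

- a free-disposal relaxation and a buyer-local simulation of it;
- a sample-splitting lemma;
- an analysis of random-order greedy for submodular maximization;
- the single-item theorem of [RWW];
- for divisible items, a fractional-knapsack prophet inequality proved with the FKG inequality.

### What is new

Our proof of the following theorem uses none of these ingredients. It treats divisible and indivisible items together.

An *$\alpha$-approximate offline rule* $X$ maps each profile $w$ to a feasible allocation $(X_1(w),\dots,X_n(w))$, possibly random, with expected welfare at least $\alpha\,\mathrm{Opt}(w)$.

**Theorem 1.** *For valuations with supporting prices, every $\alpha$-approximate offline rule gives an $\alpha/2$-competitive single-sample algorithm in the Game of Googol. The algorithm makes $n+1$ calls to the rule and $O(n^2+nm)$ further operations.*

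**Corollary 2.** *In the Game of Googol with one sample, or with any larger number of samples:*

1. *There is a $1/2$-competitive algorithm for valuations with supporting prices, including the three classes above. This ratio is optimal.*
2. *For XOS, the ratio $1/2$ is achieved in polynomial time with demand and supporting-price queries.*
3. *For concave capped-XOS, the ratio $1/2-\varepsilon$ is achieved in polynomial time with the value and first-order oracles assumed in [CD1].*

Section 3 also derives the guarantees of the black-box reductions of [CD1] from Theorem 1.

As in the definition of the game in [DKLRS], the adversary fixes the order before the bits are drawn. The threshold algorithm of [CD1] also tolerates an order chosen afterwards, and we do not claim the ratio $1/2$ for such orders. To cover that reading of their theorem as well, the appendix gives a short proof of $1/(6\sqrt3)$ for them. Nothing else depends on the appendix.

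### Related ideas

Offering an item to each buyer with probability exactly $1/2$ is the idea of Alaei's "magician" [A], which needs known probabilities. Taking a tentative bundle from an offline solution, and conditioning backwards in time, appears in the secretary algorithm of [KRTV]. Random hybrids of two sample profiles are used in [CD2]. Hybrids of sample and real values, with an exact distributional invariant, are used for matroids in [ABHHMS].

We add two steps. We re-randomize the *past* buyers at every arrival, and we use the offline allocation of the sample to replace, in expectation, what each buyer takes.

## 2. Proof of Theorem 1

For notation, number the buyers in order of arrival. The rule $X$ always sees them under their original names, and each call uses fresh randomness. Write $\odot$ for the coordinatewise product, which is intersection when items are indivisible.

The algorithm keeps a *shelf* $Z_i$, the goods on offer to buyer $i$.

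> **Algorithm.** Compute $(H_1,\dots,H_n)=X(s)$. Toss one fair coin $T\in\{0,1\}$ and set $Z_1=(1-T)\mathbf 1$. When buyer $i$ arrives:
>
> 1. For each $k<i$, let $u_k$ be $s_k$ or $r_k$ according to a fresh fair coin. Form the profile
> $$W^i=(u_1,\dots,u_{i-1},\;r_i,\;s_{i+1},\dots,s_n).$$
> 2. Compute $B_i=X_i(W^i)$ and give buyer $i$ the bundle $Y_i=B_i\odot Z_i$.
> 3. Set $Z_{i+1}=Z_i-Y_i+T H_i$.

If $T=0$, everything starts on the shelf. If $T=1$, the shelf starts empty, and $H_i$ is added just after buyer $i$ leaves.

**Feasibility.** Since $0\le B_i\le\mathbf 1$, all $Z_i$ and $Y_i$ are nonnegative. Summing step 3 gives

$$Z_{i+1}+\sum_{k\le i}Y_k=(1-T)\mathbf 1+T\sum_{k\le i}H_k\le\mathbf 1 .$$

So the allocation is feasible, $Z_i\le\mathbf 1$, and $Y_i\le B_i$. For indivisible items all these vectors are integral.

**Two observations.** Condition on all of $\sigma$ and on all randomness used before buyer $i$ arrives. This fixes $Z_i$. The valuations $u_k$ are still independent and uniform on $\{v_k^0,v_k^1\}$, so the conditional law of $W^i$ depends only on $\sigma_{\ge i}=(\sigma_i,\dots,\sigma_n)$. Hence:

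**(A)** Given $\sigma_{\ge i}$, the pair $(r_i,B_i)$ is independent of $Z_i$.

Now condition only on $\sigma_{>i}$. In each of $W^i$ and $s$, the first $i$ coordinates are independent and uniform, and the others equal $s_{i+1},\dots,s_n$. Hence:

**(B)** Given $\sigma_{>i}$, the profiles $W^i$ and $s$ have the same law. Therefore so do the pairs $(r_i,B_i)$ and $(s_i,H_i)$.

**The shelf is half full on average.** We claim that for every $i$,

$$\mathbb E[Z_i\mid\sigma_{\ge i}]=\tfrac12\mathbf 1. \tag{2}$$

This holds for $i=1$ because $T$ is fair. If it holds for $i$, then (A) gives

$$\mathbb E[Y_i\mid\sigma_{\ge i}]=\tfrac12\,\mathbb E[B_i\mid\sigma_{\ge i}].$$

Average over $\sigma_i$, and use that $T$ is independent of $(\sigma,H)$. Step 3 then gives

$$\mathbb E[Z_{i+1}\mid\sigma_{>i}]
=\tfrac12\mathbf 1-\tfrac12\,\mathbb E[B_i\mid\sigma_{>i}]+\tfrac12\,\mathbb E[H_i\mid\sigma_{>i}].$$

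The last two terms cancel by (B). This proves (2).

**Welfare.** Let $q$ be the supporting prices of $r_i$ at $B_i$, chosen as a function of $(r_i,B_i)$. Then

$$\mathbb E\,r_i(Y_i)\;\ge\;\sum_j\mathbb E[q_jB_{ij}Z_{ij}]\;=\;\tfrac12\,\mathbb E\,r_i(B_i)\;=\;\tfrac12\,\mathbb E\,s_i(H_i). \tag{3}$$

The inequality is (1). The first equality uses (A) and (2), and the second uses (B). Summing over $i$, the expected welfare is at least $\frac\alpha2\,\mathbb E\,\mathrm{Opt}(s)=\frac\alpha2\,\mathbb E\,\mathrm{Opt}(r)$. ∎

## 3. Choosing the offline rule

We now prove Corollary 2. In the game with $k$ samples, each buyer has $k+1$ valuations in uniformly random order. Ignore all samples but the first. Conditioned on the ignored samples, what remains is the one-sample game. So it suffices to treat one sample.

**Part 1.** Apply Theorem 1 with an optimal allocation as $X$.

Optimality follows from the classical example with one item. The first buyer has value $1$. The second has value $1/\varepsilon$ with probability $\varepsilon$, and value $0$ otherwise. Every online algorithm earns at most $1$ in expectation, while $\mathbb E\,\mathrm{Opt}=2-\varepsilon$. The same example works for a divisible item with linear valuations.

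**Part 2.** The greedy rule of [DNS] already gives the ratio $1/4>1/(6\sqrt3)$ in polynomial time. We recall its analysis.

Start with prices $p=0$. Each buyer $i$ in turn takes a set $S$ maximizing $w_i(S)-p(S)$, removing its items from their previous owners. The prices on $S$ are then reset to her supporting prices $q$. Prices never fall, because $q_j\ge w_i(S)-w_i(S\setminus\{j\})\ge p_j$ for $j\in S$. The total price rises by exactly her utility. So if $p$ is the final price vector and $(O_i)$ is an optimal allocation,

$$p([m])\ge\sum_i\bigl(w_i(O_i)-p(O_i)\bigr)\ge\mathrm{Opt}(w)-p([m]).$$

By (1), the final welfare is at least $p([m])$. Thus $\alpha=1/2$.

To reach the ratio $1/2$, use the configuration LP:

$$\max\sum_{i,S}\lambda_{i,S}\,w_i(S)\quad\text{subject to}\quad\sum_S\lambda_{i,S}=1\ \ \forall i,\qquad\sum_i\sum_{S\ni j}\lambda_{i,S}\le1\ \ \forall j,\qquad\lambda\ge0 .$$

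Its value is at least $\mathrm{Opt}(w)$. An optimal solution $\lambda(w)$ of polynomial support can be computed deterministically with demand and value queries, in time polynomial in $n$, $m$ and the bit length of the values [BN]. A supporting-price query answers a value query.

Make two changes to the algorithm.

- Draw $B_i=S$ with probability $\lambda_{i,S}(W^i)$.
- Form $H$ by giving each item $j$ to at most one buyer, choosing buyer $i$ with probability $\sum_{S\ni j}\lambda_{i,S}(s)$.

Then $H$ is feasible, and (A) and the first sentence of (B) still hold. The mean of $B_i$ given $W^i$ and the mean of $H_i$ given $s$ are the same function of the profile. So the cancellation that proves (2) is unchanged. The first two steps of (3) now give

$$\mathbb E\,r_i(Y_i)\ge\tfrac12\,\mathbb E\,r_i(B_i)=\tfrac12\,\mathbb E\sum_S\lambda_{i,S}(s)\,s_i(S).$$

The sum of the right side over $i$ is at least $\frac12\mathbb E\,\mathrm{Opt}(s)$.

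**Part 3.** The offline problem maximizes a concave function over a product of simplices. Its optimum lies between $V=\max_iw_i(\mathbf 1)$ and $nV$. Standard concave maximization to additive error $2\varepsilon V$ therefore gives $\alpha=1-2\varepsilon$. ∎

**The black-box reductions of [CD1].** These start from an $\alpha$-competitive random-order *free-disposal* algorithm. Such an algorithm outputs overlapping bundles that can be trimmed to a feasible allocation whose expected supporting-price value is at least $\alpha\,\mathrm{Opt}$. Their Theorem 3.1 obtains the ratio $\alpha\beta_k/2$ with $k+1$ samples. Their Theorem 3.6 obtains $\beta_1\max_\theta(1-\theta)\Gamma(\theta)$ with one sample. Here $\beta_k\le1/2$ is the ratio of a $k$-sample single-item algorithm, and $\Gamma$ is an increasing function on $[0,1]$ for which one may take $\alpha=\Gamma(1)$.

Run the free-disposal algorithm offline in a random order, and trim each item in favour of the highest supporting prices. By (1), this is an $\alpha$-approximate offline rule. Theorem 1 then gives $\alpha/2$, which is at least both bounds. It uses one sample and no single-item algorithm.

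## Appendix. Orders chosen with hindsight

**Proposition 3** (essentially [CD1]). *The ratio $1/(6\sqrt3)$ is achievable for XOS and capped-XOS even if the arrival order depends on all the randomness.*

The algorithm is essentially that of [CD1], and steps 1 and 3 below adapt arguments of [RWW] and [BFFG]. We treat a divisible item as an interval of indivisible points, which removes the need for a fractional-knapsack theorem.

Let the set of *points* be $[m]$ with counting measure, or $[m]\times[0,1)$ with length. In the second case, sets are finite unions of intervals and are valued through their $m$ lengths. In both cases (1) gives each set $S$ a price density $q$ with $v(S)=\int_Sq$ and $v(S')\ge\int_{S'}q$ for $S'\subseteq S$.

The *bid* $b(v,p)$ at prices $p$ is $q\mathbf 1_S$, where $S$ maximizes $v(S)-\int_Sp$. Thus

$$\int\bigl(b(v,p)-p\bigr)^+\ge v(S')-\int_{S'}p\qquad\text{for every set }S'. \tag{4}$$

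For XOS, a bid costs one demand query and one supporting-price query. For divisible items, $S$ takes a cheapest portion of each item, leftmost first among ties. Prices therefore remain step functions with $O(n)$ pieces per item, and finding $S$ is a concave maximization when $v$ is concave. As in [CD1], we assume that these maxima are attained and ignore the arbitrarily small numerical error.

**Algorithm.** Mark each buyer independently with probability $\theta=1-1/\sqrt3$. Starting from $p=0$, scan the samples in a uniformly random order. At buyer $i$, record the current prices as $p^i$. If $i$ is marked, replace $p$ by $\max\{p,b(s_i,p^i)\}$.

Online, marked buyers get nothing. An unmarked buyer $i$ gets every unsold point at which $b(r_i,p^i)$ is positive and beats $b(s_k,p^k)$ for all unmarked $k$. Ties are broken by i.i.d. continuous tags on the valuations. Her value is at least the integral of her bid over the points she gets.

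**Proof.** In steps 1 and 2, fix a point and a level $t>0$. Let $E$ be the event that some unmarked buyer's real bid at this point exceeds $t$.

*Step 1: the point sells to a bid above $t$ with probability at least $\frac12\Pr[E]$.* Condition on the scan order, the marks, the tags and the marked samples. This fixes both bids of each unmarked buyer, but not which one is real. List these bids in decreasing order, and suppose that $N$ of them exceed $t$. For $1\le\ell\le N$, consider the event that the list starts with $\ell$ real bids followed by a sample bid. These events are disjoint, and each forces a sale above $t$ in every arrival order.

If the first $N$ bids belong to distinct buyers, these events have total probability at least $\sum_{\ell=1}^N2^{-\ell-1}=\frac12(1-2^{-N})$. This is half the conditional probability of $E$. Otherwise, let $L+1\le N$ be the first position at which a buyer repeats. The total probability is then $\sum_{\ell=1}^{L-1}2^{-\ell-1}+2^{-L}=\frac12$.

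*Step 2: $\Pr[E]\ge(1-\theta)\Pr[\text{the final price of the point exceeds }t]$.* Put $a_i=s_i$ for marked buyers and $a_i=r_i$ for the others. The profile $a$ has the law of $r$ and is independent of the marks and the scan order. Given $a$ and the scan order, the bid $b(a_i,p^i)$ depends only on earlier marks. So the first buyer in the scan for whom this bid exceeds $t$, if there is one, is unmarked with probability $1-\theta$. There is one whenever the final price exceeds $t$.

Integrating over levels and points, the expected welfare is at least $\frac{1-\theta}2\,\mathbb E\int p_{\rm final}$.

*Step 3: the final prices.* Fix $a$, write $\mathrm{Opt}=\mathrm{Opt}(a)$, and assume $n\ge2$ by adding a zero buyer. The marked buyers in scan order are distributed as the first $K$ entries of a uniform permutation, where $K\sim\mathrm{Bin}(n,\theta)$ is independent of the permutation. Let $p_k$ be the prices after its first $k$ buyers have bid, and let $P_k=\int p_k$.

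Take disjoint optimal sets $O_i$ with supporting densities $o_i$, and put $g_i(p)=\int_{O_i}(o_i-p)^+$. By (4) with $S'=O_i\cap\{o_i>p\}$, buyer $i$ facing prices $p$ raises the total price by at least $g_i(p)$. Since prices only rise, the sum of $g_i(p_k)$ over the first $k$ buyers is at most $P_k$. The sum over all buyers is at least $\mathrm{Opt}-P_k$. So the next buyer raises the total price by at least $(\mathrm{Opt}-2P_k)/(n-k)$ in conditional expectation.

With $D_k=\mathrm{Opt}-2\,\mathbb EP_k$, this says $D_{k+1}\le\bigl(1-\frac2{n-k}\bigr)D_k$. By induction,

$$D_k\le\frac{(n-k)(n-k-1)}{n(n-1)}\,\mathrm{Opt}$$

for $k\le n-1$. The bound also holds for $k=n$, since $D_n\le D_{n-1}\le0$. Averaging over $K$ gives $\mathbb EP_K\ge\frac12\bigl(1-(1-\theta)^2\bigr)\mathrm{Opt}=\mathrm{Opt}/3$.

The ratio is therefore at least $\frac{1}{2\sqrt3}\cdot\frac13=\frac1{6\sqrt3}$. ∎
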